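\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\av}{av}

\title{Dynamical Exponents of Integrable Spin Circuits\\ with Simple Lie Group Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Integrable spin chains with a nonabelian symmetry are expected to transport their Noether charges with dynamical exponent $3/2$, whatever the group and the spins. We determine the exponent at infinite temperature for the classical brickwork circuits defined by refactorization of rational loops in an arbitrary compact simple Lie group. It is either $3/2$ or $2$. It is $2$ exactly when the two spectral parameters have the same real part and the two spins have the same ratio of cubic to quadratic moment. Thus the expected exponent occurs for all simple groups, but there are interacting exceptions, including polygon recutting, and the exponent can depend on the spin space.
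\end{abstract}

\section{Introduction}

The aim of this paper is to decide which classical integrable spin circuits of rational type are superdiffusive. We treat the spins as rational loops in the symmetry group, and the time evolution as refactorization of loops.

Simulations of the classical Heisenberg circuit \cite{KP}, and of its Grassmannian generalizations \cite{KIP}, show the dynamical exponent $z=3/2$. A kinetic explanation of this value was given in \cite{GV}. Ilievski, De Nardis, Gopalakrishnan, Vasseur and Ware \cite{IDGVW} asked for necessary and sufficient conditions for $z=3/2$ in integrable dynamics; see also \cite{DMKI}. They argued that the exponent is \emph{superuniversal}, that is, independent of the simple group and of the local degrees of freedom. The same exponent has been observed in generic chiral models \cite{Muzzi,ZLKIP}. On the mathematical side, \cite{Doyon} gives lower bounds under clustering hypotheses, and the recent preprint \cite{XXZ} announces a proof of the transport exponents of the quantum XXZ chain. Here we answer the question of \cite{IDGVW} for the following class of models.

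Let $K$ be a compact connected simple Lie group with trivial center, and let $G\subset GL(\mathfrak g)$ be its complexification. Let $\Omega$ be the group of rational $G$-valued functions $L(\lambda)$ which are $K$-valued for real $\lambda$ and satisfy $L(\infty)=1$. The \emph{charge} $S(L)\in\mathfrak k$ is defined by
\[
L(\lambda)=1+S(L)\lambda^{-1}+O(\lambda^{-2}).
\]
It is additive under products. A \emph{type} is a pair $e=(a,\xi)$, where $\im a>0$ and $\xi$ is a nonzero dominant coweight. Put $z_a=(\lambda-a)/(\lambda-\bar a)$. The \emph{spin space} $\mathcal S_e$ consists of those $L\in\Omega$ whose only pole in the upper half plane is $a$, and which near $a$ have the form $g_1z_a^{-\xi}g_2$, with $g_1,g_2$ holomorphic and $G$-valued. For minuscule $\xi$ this is a compact Hermitian symmetric space. In general it is a Schubert cell of the affine Grassmannian, which allows us to include $G_2$, $F_4$ and $E_8$.

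If $e=(a,\xi)$, $e'=(a',\xi')$ and $a\ne a'$, the equation
\begin{equation}\label{gate}
LL'=\tilde L'\tilde L,\qquad L,\tilde L\in\mathcal S_e,\quad L',\tilde L'\in\mathcal S_{e'},
\end{equation}
defines a Yang--Baxter map in the sense of \cite{Ves}. We use it as the gate of a brickwork circuit. Equivalently, we put spins of type $e$ on the horizontal edges of $\Z^2$ and spins of type $e'$ on the vertical edges, and impose \eqref{gate} on each square. The vertex $(x+t,x-t)$ has position $x$ and time $t$.

The paper is arranged as follows. In Section~\ref{loops} and the Appendix we construct probability measures $\mu_e$ on the spin spaces whose products are preserved by \eqref{gate}. In the symmetric space case they are the uniform measures. Independent spins with these laws form the infinite temperature state. Put
\[
\chi_e=\E|S(L)|^2,\qquad \tau_e=\E\tr\big(-iS(L)\big)^3 .
\]
The trace is taken in the defining representation if $\mathfrak k=\mathfrak{su}(n)$, and we set $\tau_e=0$ for all other $\mathfrak k$. The signed sum $h(D)$ of the charges along a lattice path from $0$ to $D$ does not depend on the path. Up to sign, the charge which passes an observer moving with velocity $v$ is
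\[
J_t=h\big(\lfloor(v+1)t\rfloor,\lfloor(v-1)t\rfloor\big).
\]
We take $v=(\chi_{e'}-\chi_e)/(\chi_e+\chi_{e'})$, the classical form of the drift velocity in \cite{ZLKIP}. For any other velocity $\E|J_t|^2$ grows linearly. The dynamical exponent is defined by $\E|J_t|^2=t^{1/z+o(1)}$.

In Section~\ref{busemann} we show that the Lyapunov exponents of the Lax matrices satisfy a linear elliptic system in the spectral parameter. In Sections~\ref{upper} and~\ref{lower} we use the boundary regularity of this system to prove the main result.

\begin{theorem}\label{main}
Let $p,\varepsilon>0$. There are $c,C>0$ such that the following hold for all large $t$.

{\rm (a)} If $\re a\ne\re a'$, or if $\tau_e/\chi_e\ne\tau_{e'}/\chi_{e'}$, then
\[
ct^{1/3}\le\|J_t\|_{L^p}\le Ct^{1/3},\qquad\text{so that } z=3/2 .
\]

{\rm (b)} In all other cases
\[
ct^{1/4}\le\|J_t\|_{L^p}\le Ct^{1/4+\varepsilon},\qquad\text{so that } z=2 .
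\]
\end{theorem}

The proof uses many commuting circuits at once. An \emph{alphabet} is a finite set $\A$ of types $e=(a_e,\xi_e)$ with distinct poles. The spins and the function $h$ are then defined on $\Z^\A$, and Theorem~\ref{main} is the two-letter case of the following statement.

\begin{theorem}\label{general}
Let $D\in\R^\A$ satisfy $\sum D_e\chi_e=0$, and put $J_t=h(\lfloor tD\rfloor)$.

{\rm (a)} If $\sum D_e\chi_e\re a_e\ne0$ or $\sum D_e\tau_e\ne0$, the bounds in Theorem~{\rm\ref{main}(a)} hold.

{\rm (b)} Otherwise the upper bound in Theorem~{\rm\ref{main}(b)} holds. The lower bound holds if $\sum D_e\chi_eb_e\ne0$, where $b_e=5(\re a_e)^2-(\im a_e)^2$.
\end{theorem}

In Section~\ref{examples} we work out the $SU(n)$ case. One consequence is that superuniversality fails for circuits unless a nondegeneracy condition is added.

\begin{corollary}\label{cor}
Suppose that both spins lie in the Grassmannian of $m$-planes in $\mathbb C^n$, and that $a\neq a'$ are purely imaginary. Then $z=3/2$ if $n\ne2m$, and $z=2$ if $n=2m$. In particular, recutting of a random polygon in $\R^3$ with two alternating edge lengths has $z=2$.
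\end{corollary}

Our results concern classical spins in discrete time at infinite temperature. They say nothing about the scaling function. We have not removed the $\varepsilon$ in Theorem~\ref{main}(b), nor the extra hypothesis for the lower bound in Theorem~\ref{general}(b), which is automatic for two letters.

\section{Rational loops}\label{loops}

Fix a $K$-invariant Hermitian inner product on $\mathfrak g$. Let $\mathcal O_a$ and $\mathcal K_a$ be the holomorphic and meromorphic germs at $a$, and let $\Gr_a=G(\mathcal K_a)/G(\mathcal O_a)$. An element $F\in\Omega$ has a class $[F]_a\in\Gr_a$ at each point of the upper half plane.

\begin{lemma}\label{classes}
Any family of classes $x_a\in\Gr_a$, $\im a>0$, trivial for all but finitely many $a$, comes from a unique $F\in\Omega$.
\end{lemma}

\begin{proof}
For a single point this is the identification of based polynomial loops in $K$, in the variable $z_a$, with the affine Grassmannian \cite[Chapter~8]{PS}. If $F$ has the required classes at some points and is regular at a further point $a$, multiply it on the right by the loop with the single pole $a$ and class $F^{-1}x_a$. This gives existence. If $F$ and $F'$ have the same classes, then $F^{-1}F'$ is regular in the closed upper half plane. By reflection it is regular everywhere, so it equals $1$.
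\end{proof}

Thus $\mathcal S_e$ is identified with the $G(\mathcal O_a)$-orbit $X_e$ of $z_a^{-\xi}$ in $\Gr_a$. For $a\ne a'$ the map
\begin{equation}\label{coords}
\mathcal S_e\times\mathcal S_{e'}\to X_e\times X_{e'},\qquad
(L,L')\mapsto\big([LL']_a,[LL']_{a'}\big)=\big([L]_a,\,L\cdot[L']_{a'}\big)
\end{equation}
is a diffeomorphism. The same holds with the factors reversed, so \eqref{gate} defines a bijection.

We now define the measures. The construction uses the known relation between the determinant line and the canonical bundle of a Schubert cell \cite{BD}. Let $H\subset L^2(\R,\mathfrak g)$ be the Hardy space of the upper half plane. Elements of $\Omega$ act unitarily on $L^2$. If closed subspaces $W,W'$ contain a common closed subspace $W_0$ of finite codimension, put
\[
(W|W')=\det(W/W_0)\otimes\det(W'/W_0)^* .
\]
With the quotient norms this is a Hermitian line independent of $W_0$, and the natural map $(W|W')\otimes(W'|W'')\to(W|W'')$ is an isometry.

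Let $\mathfrak g_a=\mathfrak g\otimes\mathcal O_a$. Algebraically, $(H|FH)$ is the tensor product over the poles of $F$ of the lines $(\mathfrak g_a|F\mathfrak g_a)$, defined in the same way. The tangent space to the orbit at $[F]_a$ is $\mathcal T=\mathfrak g_a/(\mathfrak g_a\cap F\mathfrak g_a)$. Both $\mathfrak g_a$ and $F\mathfrak g_a$ are their own annihilators for the residue at $a$ of the Killing form times $dz_a$. Hence $F\mathfrak g_a/(\mathfrak g_a\cap F\mathfrak g_a)$ is dual to $\mathcal T$, and
\begin{equation}\label{canonical}
(\mathfrak g_a|F\mathfrak g_a)\simeq(\det\mathcal T)^{\otimes2},
\end{equation}
equivariantly for $G(\mathcal O_a)$. A norm on $(\det\mathcal T)^{\otimes 2}$ is a volume density. So the norm on $(H|LH)$ defines a measure on $\mathcal S_e$. Its total mass is finite by Proposition~\ref{finite}, and we normalize it to obtain $\mu_e$.

This construction depends on $a$ only through the coordinate $z=z_a$. It is invariant under $K$ and under rotations of $z$. In other words $L=\gamma(z_a)$, where the law of $\gamma$ depends only on $\xi$, and is unchanged by conjugation by $K$ and by $\gamma(z)\mapsto\gamma(uz)\gamma(u)^{-1}$, $|u|=1$. Consequently $S(L)$ has mean zero and scalar covariance. Also $\chi_e>0$, since otherwise $\gamma'$ would vanish on the whole circle. The loop $\gamma$ is a unitary Laurent polynomial of degree at most $C|\xi|$, so
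\begin{equation}\label{apriori}
\log\|L(\lambda)\|\le-C|\xi|\log|z_a(\lambda)|\quad(\im\lambda>0),\qquad |S(L)|\le C|\xi|\im a .
\end{equation}

\begin{proposition}\label{invariance}
The map \eqref{gate} sends $\mu_e\otimes\mu_{e'}$ to $\mu_{e'}\otimes\mu_e$.
\end{proposition}

\begin{proof}
By \eqref{canonical}, the norm on $(H|FH)$ defines a volume on $X_e\times X_{e'}$ which does not refer to an ordering of the poles. The differential of \eqref{coords} is block triangular. Its diagonal blocks are the identity and the action of the germ of $L$ at $a'$. On the squares of the determinant lines it therefore induces, up to sign, the map
\[
(H|LH)\otimes(H|L'H)\to(H|LH)\otimes(LH|LL'H)\to(H|LL'H).
\]
This is an isometry, because $L$ is unitary. So both product measures correspond to the same normalized volume on $X_e\times X_{e'}$.
\end{proof}

We identify each $e\in\A$ with a basis vector of $\Z^\A$.

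\begin{proposition}\label{field}
There are random elements $T(D,D')\in\Omega$, $D,D'\in\Z^\A$, such that
$T(D,D')T(D',D'')=T(D,D'')$, and such that along every increasing lattice path the spins $T(D,D+e)$ are independent with laws $\mu_e$. Their joint law is translation invariant, and is consistent with enlargement of $\A$.
\end{proposition}

\begin{proof}
In a box, put independent spins on one increasing path joining the extreme corners. The class at $a_e$ of a partial product depends only on the $e$-coordinate of its endpoint. For a vertex $D$, let $F(D)\in\Omega$ have at each $a_e$ the class belonging to the coordinate $D_e$. Put $T(D,D')=F(D)^{-1}F(D')$. Then $T(D,D+e)\in\mathcal S_e$. Any two increasing paths with the same ends differ by successive moves across squares, so Proposition~\ref{invariance} gives the independence. The law on a box is determined by the stated properties. This gives consistency and translation invariance, and Kolmogorov's theorem completes the proof.
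\end{proof}

We put $h(D)=S(T(0,D))$, so that $h(D')-h(D)=S(T(D,D'))$.

\section{Busemann functions}\label{busemann}

From now on we use the coordinate $k=x+iy=-1/\lambda$. The pole of type $e$ is at $k_e=-1/a_e$, and we put
\[
\ell_e(k)=-\log|z_{a_e}|=\log\frac{|k-\bar k_e|}{|k-k_e|}.
\]
We write $B_r=\{|k|<r,\ y>0\}$, and $\av_r$ for the average over $B_r$. Only the coweights of the given alphabet and the fundamental coweights will occur in estimates, and constants may depend on these.

Let $G=K\exp(\mathfrak a)N$ be the Iwasawa decomposition. Let $\rho\in\mathfrak a$ be half the sum of the positive roots, and let $X^+$ denote the dominant Weyl conjugate of $X\in\mathfrak a$. The Cartan projection $\kappa(g)$ is the dominant vector with $g\in Ke^{\kappa(g)}K$. Its length is comparable to $\log\|g\|$, and
\[
|\kappa(g_1gg_2)-\kappa(g)|\le|\kappa(g_1)|+|\kappa(g_2)| .
\]
If $\omega$ is a dominant weight of $G$, then $\omega(\kappa(g))$ is the logarithm of the norm of $g$ in the corresponding representation. It is therefore subharmonic when $g$ depends holomorphically on $k$.

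Let $p_\pm$ be the standard pair of opposite flags. For a flag $p=up_+$, $u\in K$, the Iwasawa cocycle is defined by $gu\in Ke^{\sigma(g,p)}N$. Put
\[
m_e(k)=\E\,\sigma(L(k),p),\qquad L\sim\mu_e,\qquad m_D=\sum D_em_e .
\]
By conjugation invariance, the law of $\sigma(L(k),p)$ does not depend on $p$.

The next lemma plays the role which the Burke property has for stationary polymers \cite{Sep}.

\begin{lemma}\label{burke}
For $D,D'$ in a given box, and $k$ in the upper half plane away from the poles, there are random $f(D,D';k)\in\mathfrak a$ and $R(D;k)\ge0$ such that

{\rm (a)} $f(D,D'')=f(D,D')+f(D',D'')$;

{\rm (b)} $|\kappa(T(D,D'))-f(D,D')^+|\le R(D)+R(D')$, where $R(D;k)$ has a law depending only on $K$, with all moments finite;

{\rm (c)} $\|f(D,D';k)-m_{D'-D}(k)\|_{L^p}\le C_p\big(\sum_e|D'_e-D_e|\,\ell_e(k)^2\big)^{1/2}$.
\end{lemma}

\begin{proof}
Let $D_-\le D_+$ be the extreme corners. Take uniformly distributed flags $p,q$, independent of each other and of the spins. For fixed $k$ put
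\[
p(D)=T(D,D_+)p,\qquad q(D)=T(D,D_-)q,\qquad f(D,D')=\sigma\big(T(D,D'),p(D')\big).
\]
Part (a) is the cocycle identity. Along an increasing path to $D_+$, the flag $p(D+e)$ depends only on $p$ and on later spins. Hence the increments $f(D,D+e)$ along the path are independent. They have means $m_e$, and by \eqref{apriori} they are bounded by $C\ell_e$. Joining $D$ and $D'$ to their coordinatewise maximum and applying Hoeffding's inequality gives (c).

The flags $p(D)$ and $q(D)$ are uniform. They are independent, since they involve disjoint parts of an increasing path through $D$. Thus almost surely $(p(D),q(D))=g(D)(p_+,p_-)$, with $g(D)=un\in KN$. Put $R(D)=|\kappa(g(D))|$. The entries of $n$ are rational functions of the uniform flag $u^{-1}q(D)$, so $R(D)$ has all moments. The element $g(D)^{-1}T(D,D')g(D')$ fixes $p_+$ and $p_-$, so it lies in the complex torus. Since $\sigma(g(D),p_+)=0$, its modulus is $e^{f(D,D')}$. This proves (b).
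\end{proof}

\begin{lemma}\label{expansion}
We have $m_e=F_\xi(u)$, where $F_\xi$ is real analytic on $(-1,1)$ and
\[
u=\frac{1-|z_a|^2}{1+|z_a|^2}=\frac{2y\im a}{1+2x\re a+|a|^2|k|^2}.
\]
As $k\to k_e$, $m_e/\ell_e\to\xi$. As $k\to0$,
\begin{equation}\label{taylor}
m_e(k)=c_K\chi_ey^2\big(1-4x\re a+2b_ex^2\big)\rho+\tau_ey^3\nu+O\big(y^3|k|+|k|^5\big),
\end{equation}
where $c_K>0$ and $0\ne\nu\in\mathfrak a$ depend only on $K$.
\end{lemma}

\begin{proof}
We may average over $p$ in the definition of $m_e$. The function $g\mapsto\int\sigma(g,p)\,dp$ is real analytic and $K$-bi-invariant. So the first assertion follows from the rotation invariance of $\mu_e$ and the boundedness of the loops $\gamma$. For $L=g_1z_a^{-\xi}g_2$ and generic $p$ we have $\sigma(L(k),p)/\ell_e\to\xi$. Dominated convergence gives the second assertion.

For $X\in i\mathfrak k$ put $\Phi(X)=\int\sigma(e^X,p)\,dp$. If $v$ is a uniformly rotated unit vector of highest weight $\omega$, then
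\[
\omega(\Phi(X))=\tfrac12\,\E\log\langle e^{2X}v,v\rangle .
\]
The Taylor coefficients are invariant polynomials, so the linear one vanishes. The quadratic one is $\E\big(\langle X^2v,v\rangle-\langle Xv,v\rangle^2\big)$. By the formula for the Casimir eigenvalue this equals $2\omega(\rho)|X|^2/\dim K$.

Invariant cubics exist only for $\mathfrak{su}(n)$, $n\ge3$, so in other cases $\nu$ may be chosen arbitrarily. For $\mathfrak{su}(n)$ the cubic term of $\Phi$ is $\nu\tr X^3$. In the defining representation the numbers $|v_i|^2$ are uniform on the simplex, and their moments give $\omega_1(\nu)=2n/(3(n+1)(n+2))\ne0$.

Near $k=0$ we have $L=\exp(-kS+k^2S_2+O(k^3))$ with $S_2\in\mathfrak k$. Hence $L(iy)\in K\exp(-iyS+O(y^3))$, and
\[
m_e(iy)=c_K\chi_ey^2\rho+\tau_ey^3\nu+O(y^4),\qquad c_K=2/\dim K .
\]
This determines $F_\xi$ up to order $u^3$. Expanding $u$ in $x$ and $y$ gives \eqref{taylor}.
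\end{proof}

\begin{proposition}\label{pde}
There is a linear map $\Gamma$ of $\mathfrak a$ such that, for all types,
\begin{equation}\label{system}
\mathcal Lm_e=-2\pi\xi\,\delta_{k_e},\qquad \mathcal L=\Delta-y^{-2}\Gamma .
\end{equation}
It is diagonalizable, its eigenvalues have the form $j(j+1)$ with integers $j\ge1$, and the eigenspace for $j=1$ is $\R\rho$.
\end{proposition}

\begin{proof}
For real $D$, Lemma~\ref{burke} shows that $M^{-1}\E\kappa(T(0,\lfloor MD\rfloor))\to m_D^+$ as $M\to\infty$, locally uniformly off the poles. So $\omega(m^+)$ is subharmonic off the poles, for every dominant $\omega$ and every real combination $m$ of the $m_e$. Coincident poles are allowed, by continuity in $a$.

Fix $k_0$, and consider the combinations $m$ with no pole at $k_0$. Their values at $k_0$ fill $\mathfrak a$, because $m_e/\ell_e\to\xi$. Choose one of them, $m'$, with $m'(k_0)=\rho$. If $m(k_0)=0$, then $m'+sm$ is dominant near $k_0$ for every real $s$. Thus $\omega(\Delta m'+s\Delta m)(k_0)\ge0$ for all $s$ and $\omega$, which forces $\Delta m(k_0)=0$. Hence $y^2\Delta m=\Gamma m$ at $k_0$, for a linear map $\Gamma$. Since $m_e$ depends only on $\xi$ and on the hyperbolic distance to $k_e$, the map $\Gamma$ does not depend on $k_0$. The logarithmic singularity at $k_e$ gives the right side of \eqref{system}.

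Write $F_\xi=\sum_{n\ge2}c_nu^n$. Since $y^2\Delta u^n=n(n-1)u^n-n(n+1)u^{n+2}$,
\[
\big(\Gamma-n(n-1)\big)c_n=-(n-1)(n-2)c_{n-2}.
\]
So $c_n$ is annihilated by $\prod_{j=1}^{n-1}(\Gamma-j(j+1))$. By analyticity the $c_n$, for all $n$ and $\xi$, span $\mathfrak a$. This gives diagonalizability and the eigenvalues. The recursion also shows that the component of $c_n$ with $j=1$ is a multiple of $c_2$, which is a nonzero multiple of $\rho$.
\end{proof}

\begin{lemma}\label{boundary}
If $\mathcal Lf=0$ and $|f|\le1$ on $B_1$, then $|f-Yy^2\rho|\le C|k|^3$ for some real $Y$ with $|Y|\le C$. A bounded solution on the whole half plane vanishes.
\end{lemma}

\begin{proof}
Let $f_j$ be the component with eigenvalue $j(j+1)$. Then $\phi=y^{-j-1}f_j$ satisfies $\phi_{xx}+\phi_{yy}+(2j+2)y^{-1}\phi_y=0$. Regarding $y$ as the radius in $\R^{2j+3}$, we see that $\phi$ is harmonic in the unit ball of $\R\times\R^{2j+3}$ away from the axis. The integral of $|\phi|$ over $\{y<\delta\}$ is $O(\delta^{j+2})=o(\delta^2)$. A cutoff argument now shows that $\phi$ is weakly harmonic across the axis. So $\phi$ and its gradient are bounded by $C$ on the ball of radius $1/2$. This gives the first assertion, and the second follows by dilation.
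\end{proof}

\section{Upper bounds}\label{upper}

Call an integer vector $E$ \emph{$r$-distant} if $|k_e|\ge4r$ whenever $E_e\ne0$. If $D'-D$ is $r$-distant, then $T(D,D')$ is holomorphic for $|k|<4r$, and we put
\[
U(D,D';r)=\sup_{|k|\le r}\log\|T(D,D';k)\| .
\]
This is symmetric in $D,D'$ and satisfies the triangle inequality.

\begin{lemma}\label{basic}
If $E=D'-D$ is $r$-distant, then

{\rm (a)} $U(D,D';r)\le C\av_{2r}|\kappa(T(D,D'))|$;

{\rm (b)} $|h(D')-h(D)|\le Cr^{-1}U(D,D';r)$;

{\rm (c)} $\|U(D,D';r)\|_{L^p}\le C_p\Big(1+\av_{2r}|m_E|+\big(\sum_e|E_e|\,r^2|k_e|^{-2}\big)^{1/2}\Big)$.
\end{lemma}

\begin{proof}
The function $\log\|T\|$ is subharmonic and nonnegative, is even in $y$, and vanishes for $y=0$. The mean value inequality gives (a). Comparison with harmonic measure in $B_r$ gives $\log\|T(iy)\|\le CUy/r$, and letting $y\to0$ gives (b). Part (c) follows from (a) and Lemma~\ref{burke}, since $\ell_e\le8r/|k_e|$ on $B_{2r}$.
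\end{proof}

Fix the alphabet $\A$ of Theorem~\ref{general} and a type $e_0\in\A$. Fix a power $r_0$ of $1/2$ with $|k_e|\ge16r_0$ for all $e\in\A$. Vectors below may belong to enlargements of $\A$.

The central estimate says that $U$ decays faster than $r^2$, once we allow a translation in the direction $e_0$. It is proved by a compactness argument in the style of \cite{AL}.

\begin{proposition}\label{step}
There is a constant $C_1$, and for each sufficiently small power $\theta$ of $1/2$ there are constants $C_p$, with the following property. Let $r\le r_0$ be a power of $1/2$, let $D'-D$ be $r$-distant, let $M\ge1$, and let $\mathcal W$ be a coset of $(\theta r)^{-2}\Z$ in $\Z$. Outside an event of probability at most $C_pM^{-p}$, the inequality $U(D,D';r)\le M$ implies that
\[
U(D,D'+we_0;\theta r)\le\theta^{5/2}M\quad\text{for some } w\in\mathcal W \text{ with } |w|r^2\le C_1M .
\]
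\end{proposition}

\begin{proof}
Suppose that for some $p$ there are data, indexed by $n$, for which the implication fails with probability greater than $nM_n^{-p}$. Then $M_n\to\infty$. We may assume that $D_n=0$, and discard all types other than $e_0$ and those occurring in $D'_n$. Along a subsequence, $r_n^{-2}m_{e_0}(r_nk)$ converges uniformly on $B_1$ to a function
\[
m_*=c_K\chi_{e_0}y^2\rho+O(|k|^3).
\]

We introduce countably many \emph{tests}. Each consists of vectors $E_n$, an open set $V\subset B_1$, and the uniform limit $m$ of $M_n^{-1}m_{E_n}(r_nk)$ on $V$.

(i) $E_n=0$, $V=B_1$, $m=0$.

(ii) For rational $s$, take $E_n=w_ne_0$ with $w_n\in\mathcal W_n$ and $w_nr_n^2/M_n\to s$. Here $V=B_1$ and $m=sm_*$.

(iii) Near a given point of $B_1$, and at equal small hyperbolic distances from it, place one pole for each fundamental coweight. By Lemma~\ref{expansion}, the point lies in a disk $V$, with closure in $B_1$ and free of these poles, such that on $\bar V$ the corresponding functions $m_i$ form a basis of $\mathfrak a$ and $\sum m_i$ is strictly dominant. Cover $B_1$ by countably many such disks, perturbing the poles so that all are distinct. For each disk and all rational $s_i$, take $E_n=\sum\lfloor M_ns_i\rfloor e_{i,n}$, where the poles of the $e_{i,n}$ are the chosen ones multiplied by $r_n$. Here $m=\sum s_im_i$.

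By Lemma~\ref{burke}, for each test the $L^1(V)$ norms of
\[
M_n^{-1}f(D_n',D_n'+E_n;r_n\cdot)-m
\quad\text{and}\quad
M_n^{-1}\big(R(0;r_n\cdot)+R(D_n'+E_n;r_n\cdot)\big)
\]
are bounded by a deterministic $o(1)$ plus a variable whose $L^q$ norms are all $O(M_n^{-1/2})$. These bounds do not depend on the box. So for fixed $j$, the probability that one of the first $j$ tests has an error exceeding $1/j$ is $O(M_n^{-p})$. Let $j=j(n)$ tend to infinity slowly, and use a box containing the vertices of the first $j(n)$ tests. We can then choose, for each $n$, a sample point at which the implication fails, in such a way that the errors of every test tend to zero.

The rest of the argument is deterministic. Put $f_n(k)=M_n^{-1}f(0,D'_n;r_nk)$. Since $X\mapsto X^+$ is Lipschitz, every test satisfies
\begin{equation}\label{close}
\big\|M_n^{-1}\kappa\big(T(0,D'_n+E_n;r_n\cdot)\big)-(f_n+m)^+\big\|_{L^1(V)}\to0 .
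\end{equation}
Test (i) shows that $|f_n|\le C$ up to an error tending to zero in $L^1$. On a disk $V$ from (iii), take for $m$ a large multiple of $\sum m_i$, so that $X+m$ is dominant whenever $|X|\le C$. By \eqref{close}, each $\omega(f_n+m)$ is then within $o(1)$ in $L^1(V)$ of an $L^1$-bounded sequence of subharmonic functions. Such a sequence is precompact in $L^1_{\rm loc}$. Along a subsequence, therefore, $f_n\to f$ in $L^1(B_1)$, with $|f|\le C$. By \eqref{close} and density, $\omega((f+m)^+)$ is subharmonic on $V$ for every real combination $m$ of the $m_i$.

Taking large positive and large negative multiples of $\sum m_i$, we obtain lower and upper bounds for the distribution $\Delta\omega(f)$ on $V$. For the upper bound we use that $-w_0$ permutes the dominant weights, where $w_0$ is the longest element of the Weyl group. So $\Delta f$ is locally bounded, and $f$ is continuous. Let $k_1\in V$ be a Lebesgue point of $\Delta f$, and choose $m$ with $(f+m)(k_1)=\pm\delta\rho$. Near $k_1$ the vector $\pm(f+m)$ is dominant, so at $k_1$
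\[
0\le\pm\omega(\Delta f+\Delta m)=\pm\omega(\mathcal Lf)+O(\delta).
\]
Letting $\delta\to0$, we conclude that $\mathcal Lf=0$.

By Lemma~\ref{boundary} there is a rational $s$, bounded by a constant which we call $C_1-1$, such that $|f+sm_*|\le C\theta^3$ on $B_{2\theta}$. Test (ii), together with \eqref{close} and Lemma~\ref{basic}(a), gives
\[
U(0,D'_n+w_ne_0;\theta r_n)\le\big(C\theta^3+o(1)\big)M_n .
\]
Here $C$ does not depend on $\theta$. For small $\theta$ this contradicts the choice of the sample points.
\end{proof}

Now fix $D\in\R^\A$ as in Theorem~\ref{general}. Put $d=3$ in case (a) and $d=4$ in case (b). By \eqref{taylor}, $m_D=O(|k|^d)$. At scale $r$ we will replace $tD$ by a much shorter vector with nearly the same mean.

\begin{lemma}\label{balayage}
If $r\le r_0$ and $N=tr^d\ge1$, there is an $r$-distant integer vector $E$ with
\[
\sum|E_e|\le CN,\qquad \av_{2r}|m_E-tm_D|\le CN^{1/2}.
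\]
Its types have fundamental coweights, and their poles can be chosen to avoid any given finite set.
\end{lemma}

\begin{proof}
Let $\psi$ be a standard cutoff, equal to $1$ for $|k|\le4r$ and to $0$ for $|k|\ge8r$. The function
\[
\phi=-\frac1{2\pi}\mathcal L(t\psi m_D)=-\frac t{2\pi}\big(2\nabla\psi\cdot\nabla m_D+m_D\Delta\psi\big)
\]
is supported in $4r\le|k|\le8r$ and is bounded by $CNr^{-2}$. Write $\phi=\sum\phi_i\xi_i$ in terms of the fundamental coweights. Let $e(k',i)$ be the type with pole at $k=k'$ and coweight $\xi_i$. Then
\[
t\psi m_D=\sum_i\int\phi_i(k')\,m_{e(k',i)}\,d^2k' ,
\]
because by \eqref{system} the difference of the two sides is a bounded solution of $\mathcal Lf=0$ on the half plane.

Choose a positive integer $n\le CN$ with $n\geq\sum\int|\phi_i|$. Let $E$ be a sum of $n$ independent terms, each equal to $\operatorname{sgn}(\phi_i(k'))\,e(k',i)$ with density $|\phi_i(k')|/n$, and to $0$ with the remaining probability. On $B_{2r}$ the function $m_E$ has mean $tm_D$ and variance at most $Cn$. The poles are almost surely distinct and avoid the given set. A suitable realization has the required properties.
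\end{proof}

Fix $0<\varepsilon\le1/20$, and fix $\theta\le2^{-7}$ as in Proposition~\ref{step}. For large $t$ put
\[
r_j=r_0\theta^j,\qquad N_j=tr_j^d,\qquad 0\le j\le j_*,
\]
where $j_*$ is the last index with $N_j\ge1$. Let $D_0=\lfloor tD\rfloor$. For $j\ge1$ let $D_j$ be given by Lemma~\ref{balayage} at scale $r_j$, with all poles distinct. The two estimates of that lemma also hold for $D_0$. For a parameter $A\ge1$ put
\[
P_j(w)=AN_j+|w|r_j^2,\qquad M_j(w)=(AN_j)^{1/2}P_j(w)^\varepsilon .
\]

\begin{proposition}\label{iteration}
For all large $A$ and $t$, with probability at least $1-C_pA^{-p}$ there are $w_j\in r_j^{-2}\Z$, $0\le j\le j_*$, such that
\begin{equation}\label{approx}
U(D_0,D_j+w_je_0;r_j)\le M_j(w_j).
\end{equation}
Moreover $|w_j|r_j^2\le(AN_j)^{3/5}$ if $d=3$, and $|w_j|\le(At)^{1/2+2\varepsilon}$ if $d=4$.
\end{proposition}

\begin{proof}
For each $j<j_*$ and $w\in r_j^{-2}\Z$, exclude the exceptional event of Proposition~\ref{step} for the pair $(D_0,D_j+we_0)$, with $r=r_j$, $M=M_j(w)$ and $\mathcal W=-w+r_{j+1}^{-2}\Z$. For each $w\in r_{j+1}^{-2}\Z$, exclude also the event
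\[
U(D_j+we_0,D_{j+1}+we_0;r_{j+1})>\tfrac12M_{j+1}(w).
\]
By Lemmas~\ref{basic}(c) and~\ref{balayage}, the left side has $L^p$ norm at most $C_pN_j^{1/2}$. So, for every $p>0$, the total excluded probability is at most
\[
C_p\sum_j\sum_{n\in\Z}(AN_j+|n|)^{-p-1}\le C'_pA^{-p}.
\]

Start with shift $0$ at $j=0$. Given \eqref{approx} at step $j$, abbreviate $P_j=P_j(w_j)$ and $M_j=M_j(w_j)$. Proposition~\ref{step} supplies $w_{j+1}$ with
\[
|w_{j+1}-w_j|r_j^2\le C_1M_j\le C_1P_j^{11/20}\le P_j/2,
\]
provided $A$ is large. Hence $P_{j+1}\ge\theta^4P_j/2$, and so
$M_{j+1}\ge\frac12\theta^{11/5}M_j\ge2\theta^{5/2}M_j$.
The triangle inequality gives \eqref{approx} at step $j+1$.

Suppose $d=3$ and $|w_j|r_j^2\le(AN_j)^{3/5}$. Then $P_j\le2AN_j$, so $C_1M_j\le(AN_j)^{3/5}$ for large $A$. Therefore
\[
|w_{j+1}|r_{j+1}^2\le2\theta^2(AN_j)^{3/5}=2\theta^{1/5}(AN_{j+1})^{3/5}\le(AN_{j+1})^{3/5}.
\]
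Suppose $d=4$. As long as $|w_j|\le At$ we have $|w_{j+1}-w_j|\le C_1(At)^{1/2}(2At)^\varepsilon$. There are at most $\log t$ steps, and the stated bound follows for large $t$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{general}]
Take $j=j_*$, so that $N_j\le C$ and $r_j\asymp t^{-1/d}$. Put $\beta=1/3$ if $d=3$, and $\beta=1/4+\varepsilon$ if $d=4$. Write
\[
h(D_0)=h(D_j)+\big(h(D_j+w_je_0)-h(D_j)\big)+\big(h(D_0)-h(D_j+w_je_0)\big).
\]
The first term is $O(r_j^{-1})$ by \eqref{apriori}. On the event of Proposition~\ref{iteration}, the third is at most $CAt^\beta$, by Lemma~\ref{basic}(b). On that event also $|w_j|\le CAt^{2\beta}$. The second term is a mean zero random walk with bounded steps, evaluated at time $w_j$. By the maximal inequality, this walk stays below $At^\beta$ at all times $|w|\le CAt^{2\beta}$, outside an event of probability at most $C_pA^{-p}$. Thus
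\[
\PP\big(|h(D_0)|>CAt^\beta\big)\le C_pA^{-p}
\]
for all large $A$ and every $p$. Integrating gives the bounds.
\end{proof}

If instead $\sum D_e\chi_e\ne0$, we can subtract a multiple of $e_0$ from $D$ and apply these bounds. This gives $\E|h(\lfloor tD\rfloor)|^2\sim t\,|\sum D_e\chi_e|$, which justifies the choice of velocity in the Introduction.

\section{Lower bounds}\label{lower}

We first show that a bounded and nontrivial holonomy forces a transfer of charge.

\begin{lemma}\label{rigidity}
Let $r_n\to0$ and $E_n\in\Z^\A$, and suppose that $r_nh(E_n)\to0$ in probability. Then for every $C_0$,
\[
\PP\big(U(0,E_n;r_n)\le C_0,\ \ U(0,E_n;r_n/2)\ge1\big)\to0 .
\]
\end{lemma}

\begin{proof}
We suppress $n$. For $s\ge0$ put $Q_s=\lfloor sr^{-2}\rfloor e_0$, and define
\begin{gather*}
T_s(k)=T(Q_s,E+Q_s;rk),\\
\Psi_s(k)=T(0,Q_s;rk),\qquad \tilde\Psi_s(k)=T(E,E+Q_s;rk).
\end{gather*}
Then $\Psi_sT_s=T_0\tilde\Psi_s$. Fix a real $k\in[-1/2,1/2]$, so that all these matrices lie in $K$. With $Z_s=(\partial_k\Psi_s)\Psi_s^{-1}$, and $\tilde Z_s$ defined similarly, differentiation gives
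\begin{equation}\label{jet}
Z_s-\Ad(T_0)\tilde Z_s=(\partial_kT_0)T_0^{-1}-\Ad(\Psi_s)\big((\partial_kT_s)T_s^{-1}\big).
\end{equation}

Put $W_s=rh(Q_s)$ and $\tilde W_s=r(h(E+Q_s)-h(E))$. The triple $(W,Z,\Psi)$ is a random walk on the group $\mathfrak k\times(\mathfrak k\rtimes K)$. The logarithm of a step is $(rS,-rS,-rkS)+O(r^2)$, and it has mean zero by conjugation invariance. By the invariance principle on Lie groups \cite{SV}, the triple converges in law to the process in which $W$ is a Brownian motion in $\mathfrak k$ and
\[
d\Psi=-k\Psi\circ dW,\qquad dZ=-\Ad(\Psi)\,dW .
\]
In the limit, $Z$ is a nondegenerate Brownian motion, and $(Z,\Psi)$ is a measurable function of $W$. The triple with tildes has the same limit. By hypothesis and translation invariance, $W_s-\tilde W_s\to0$ in probability for each $s$. Hence the two triples agree in every joint subsequential limit. It follows that
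\begin{equation}\label{agree}
Z_s-\tilde Z_s\to0,\qquad\Psi_s-\tilde\Psi_s\to0\qquad\text{in probability}.
\end{equation}

Let $\mathcal E_s$ be the event in the statement, translated by $Q_s$. Suppose that its probability is at least $c>0$ along a subsequence. By Montel's theorem and the identity theorem, there are $\delta>0$ and a finite set $I\subset[-1/2,1/2]$, depending only on $C_0$, such that on $\mathcal E_s$ we have $\|T_s(k)-1\|>\delta$ for some $k\in I$. On $\mathcal E_s$ we also have $|(\partial_kT_s)T_s^{-1}|\le C'$ for all $k\in I$, by Cauchy's estimate.

Fix an integer $q\ge2(\dim K+1)/c$, and consider the times $s_0,2s_0,\dots,qs_0$. With probability at least $c/2$, the event $\mathcal E_s$ occurs for at least $\dim K+1$ of these times. Call them good. By \eqref{jet} and \eqref{agree}, outside an event of probability $o(1)$, all good $s,s'$ and all $k\in I$ satisfy
\[
\big|(1-\Ad T_0)(Z_s-Z_{s'})\big|\le2C'+1 .
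\]
For each $k$, the limiting law of the $q$ points $s_0^{-1/2}Z_{is_0}$ does not depend on $s_0$, and almost surely any $\dim K+1$ of them span $\mathfrak k$ affinely. Choose $s_0$ large, and then $n$ large. With probability at least $c/4$, there are good times and $\|T_0(k)-1\|\le\delta/2$ for all $k\in I$. But by \eqref{agree}, $\|T_s-1\|-\|T_0-1\|\to0$ in probability. This contradicts the choice of $\delta$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{general}]
By \eqref{taylor}, the hypotheses imply that $m_D$ vanishes to order exactly $d$ at $k=0$. It suffices to show that $t^{-1/d}h(\lfloor tD\rfloor)$ cannot tend to zero in probability along a sequence $t\to\infty$. Indeed, this gives $\PP(|J_t|\ge ct^{1/d})\ge c$ for some $c>0$ and all large $t$.

Suppose there is such a sequence. Fix $A$ so that the event of Proposition~\ref{iteration} has probability at least $9/10$. Let $N$ be a large constant, and let $j$ be the last index with $N_j\ge N$. Put $r=r_j\asymp t^{-1/d}$. We will contradict Lemma~\ref{rigidity} at this scale.

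As $r\to0$, the functions $r^{-d}m_D(rk)$ and $r^{-2}m_{e_0}(rk)$ converge to nonzero homogeneous polynomials of different degrees. So for large $t$ and all $w$,
\[
\av_{r/2}|tm_D+wm_{e_0}|\ge cQ(w),\qquad Q(w)=N_j+|w|r^2,
\]
with $c$ independent of $N$. By Lemmas~\ref{burke} and~\ref{balayage}, the quantity $\av_{r/2}|\kappa(T(0,D_j+we_0))|$ differs from the left side by a variable of $L^4$ norm at most $CQ(w)^{1/2}$. A union bound shows that, outside an event of probability at most $C/N$,
\[
U(0,D_j+we_0;r/2)\ge c'Q(w)\qquad\text{for all } w\in r^{-2}\Z .
\]
On the other hand $M_j(w)\le(AQ(w))^{11/20}$. We can therefore fix $N$ so large that, with probability at least $8/10$, both \eqref{approx} and the inequality
\begin{equation}\label{nontrivial}
U(0,D_0;r/2)\ge1
\end{equation}
hold. From now on constants may depend on $A$ and $N$.

It remains to bound $n_j=w_jr^2\in\Z$. Put
\[
X_n=r\big(h(D_j+nr^{-2}e_0)-h(D_j)\big).
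\]
With probability tending to one, $r|h(D_0)|\le1$. In that case \eqref{approx}, \eqref{apriori} and Lemma~\ref{basic}(b) give $|X_{n_j}|\le C_2(1+|n_j|)^\varepsilon$.

Here we use transience. A nondegenerate random walk in dimension $\dim K\ge3$ lies, after $m$ steps, in a given ball of radius $R\ge1$ with probability at most $C(R/\sqrt m)^3$ \cite{Ess}. Hence, uniformly in $r$,
\[
\PP\big(|X_n|\le C_2(1+|n|)^\varepsilon\big)\le C|n|^{3\varepsilon-3/2}.
\]
This is summable in $n$. So there is a constant $n_*$ such that, with probability at least $6/10$, we have \eqref{approx}, \eqref{nontrivial} and $|n_j|\le n_*$. On this event
\[
U(0,D_0;r)\le C+\max_{|n|\le n_*}U(0,D_j+nr^{-2}e_0;r).
\]
The right side has bounded expectation, by Lemma~\ref{basic}(c). Thus for some $C_0$, the inequalities $U(0,D_0;r)\le C_0$ and \eqref{nontrivial} hold together with probability at least $1/2$. This contradicts Lemma~\ref{rigidity}.
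\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The vector $D=(v+1,v-1)$ is a positive multiple of $(1/\chi_e,-1/\chi_{e'})$. So $\sum D_e\chi_e=0$, and the other three sums in Theorem~\ref{general} are positive multiples of
\[
\re a-\re a',\qquad \tau_e/\chi_e-\tau_{e'}/\chi_{e'},\qquad b_e-b_{e'} .
\]
If the first vanishes, then $\im a\ne\im a'$, so the third does not.
\end{proof}

\section{The $SU(n)$ case}\label{examples}

Let $K=PSU(n)$, and let $\xi$ be the $m$th fundamental coweight. A spin is then an orthogonal projection $P$ of rank $m$. Up to a scalar factor,
\[
L(\lambda)=\lambda-\re a+i(\im a)(2P-1).
\]
When $\im a=\im a'$, equation \eqref{gate} gives the untwisted circuits of \cite{KIP,KP}, and these fall under Theorem~\ref{main}(a).

\begin{proof}[Proof of Corollary~\ref{cor}]
Here $-iS=2(\im a)(P-m/n)$. With the trace norm,
\[
\chi_e=4(\im a)^2\,\frac{m(n-m)}n,\qquad \frac{\tau_e}{\chi_e}=2(\im a)\,\frac{n-2m}n .
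\]
Since $\im a\ne\im a'$, the two ratios agree exactly when $n=2m$. Theorem~\ref{main} now gives the exponents.

For $n=2$, regard $X=(\im a)(2P-1)$ as a vector in $\R^3$. Equation \eqref{gate} reads
\[
(\lambda+iX)(\lambda+iX')=(\lambda+i\tilde X')(\lambda+i\tilde X).
\]
It preserves the sum and the cross product of two consecutive vectors, and exchanges their lengths. If the vectors are the edges of a polygon, this reflects their common vertex in the perpendicular bisector of its two neighbors. This is Adler's recutting \cite{Adler}, performed in space.
\end{proof}

For example, with $SU(4)$ symmetry and poles $i$ and $2i$, spins in $\mathbb{CP}^3$ give $z=3/2$, whereas spins in the Grassmannian of $2$-planes give $z=2$. This dependence on the spin space is special to $\mathfrak{su}(n)$, $n\ge3$. For all other simple algebras the criterion for $z=3/2$ is simply $\re a\ne\re a'$.

The system \eqref{system} can be checked directly in low rank. Let
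\[
Q_1=\frac{\ell_e}u-1,\qquad Q_2=\frac{3-u^2}{2u^2}\,\ell_e-\frac3{2u}
\]
be the Legendre functions of the second kind with argument $1/u$. They satisfy $y^2\Delta Q_j=j(j+1)Q_j$. Integration over the spin space gives $m_e=Q_1\xi$ for $\mathbb{CP}^1$. For $\mathbb{CP}^2$ the first diagonal entry of $m_e$ is $\frac12Q_1+\frac16Q_2$. The term $Q_2$, which vanishes like $y^3$, is the source of the cubic condition in Theorem~\ref{main}.

\appendix
\section{Appendix}

\begin{proposition}\label{finite}
The measure on $\mathcal S_e$ defined by the norm on $(H|LH)$ is finite.
\end{proposition}

We use Lu's root subgroup coordinates \cite{Lu}, in the Kac--Moody form proved by Pickrell \cite[Section~5 and Appendix~A]{Pic}. The statement needed is the following. Let $N^\pm$ be the unipotent subgroups of the loop group, and let $w$ lie in the affine Weyl group. Let $\beta_1,\dots,\beta_m$ be the positive roots which $w$ makes negative, ordered by a reduced word. Then $N^-\cap w^{-1}N^+w$ has global coordinates $\zeta\in\mathbb C^m$. The element $l(\zeta)$ is the lower triangular factor of a unitary loop $g(\zeta)$, and Haar measure and the basic matrix coefficient $\sigma_0$ are given by
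\begin{equation}\label{lu}
dl=\prod_j(1+|\zeta_j|^2)^{\hat\rho(\beta_j^\vee)-1}d^2\zeta_j,\qquad
|\sigma_0(g)|^2=\prod_j(1+|\zeta_j|^2)^{-\Lambda_0(\beta_j^\vee)} .
\end{equation}
Here $\Lambda_0$ is the basic weight, $\hat\rho=\rho+h^\vee\Lambda_0$, and $h^\vee$ is the dual Coxeter number.

\begin{proof}
We work in the variable $z=z_a$, with $H$ the Hardy space of the disk. Let $\eta$ be the dominant conjugate of $-\xi$. Let $\mathcal N$ be the unipotent group whose Lie algebra is spanned by the $z^i\mathfrak g_\alpha$ with $\alpha>0$ and $0\le i<\alpha(\eta)$. The map $n\mapsto nz^\eta$ identifies $\mathcal N$ with a Zariski open dense subset of $X_e$. By the equivariance of \eqref{canonical}, our measure there is $\|n\cdot v\|\,dn$, where $v$ is a unit vector in $(H|z^\eta H)$ and $dn$ is a Haar measure.

For large $M$, the element $n$ acts with determinant one on $H/z^MH$, and its compression to $z^\eta H/z^MH$ is unipotent. Hence $\|n\cdot v\|$ is the modulus of the determinant of the orthogonal projection $nz^\eta H\to z^\eta H$. With $l=z^{-\eta}nz^\eta$, this equals the corresponding quantity for $lH\to H$.

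The elements $l$ form the group with root spaces $z^{-i}\mathfrak g_\alpha$, $\alpha>0$, $1\le i\le\alpha(\eta)$. This is $N^-\cap w^{-1}N^+w$, where $w$ differs from the translation $z^\eta$ by an element of length zero. We have $lH=gH$. So the density is $\det(A^*A)^{1/2}$, where $A$ is the Toeplitz operator of $g$ in the adjoint representation. That representation has Dynkin index $2h^\vee$, so the density equals $|\sigma_0(g)|^{2h^\vee}$; see \cite{PS} for the identification of $\sigma_0$ with the Toeplitz determinant.

In the product of the two expressions from \eqref{lu}, the terms involving $\Lambda_0$ now cancel. The finite part of $\beta_j$ is $-\alpha_j$, for a positive root $\alpha_j$. Thus the measure is a constant multiple of
\[
\prod_j(1+|\zeta_j|^2)^{-1-\rho(\alpha_j^\vee)}\,d^2\zeta_j .
\]
Since $\rho(\alpha_j^\vee)\ge1$, every factor has finite mass.
\end{proof}

\begin{thebibliography}{99}

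\bibitem{Adler} Adler V.E., Recuttings of polygons, \emph{Funct. Anal. Appl.} \textbf{27} (1993), 141--143.

\bibitem{AL} Avellaneda M., Lin F.-H., Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} \textbf{40} (1987), 803--847.

\bibitem{BD} Beilinson A., Drinfeld V., Quantization of Hitchin's integrable system and Hecke eigensheaves, preprint.

\bibitem{DMKI} De Nardis J., Medenjak M., Karrasch C., Ilievski E., Universality classes of spin transport in one-dimensional isotropic magnets: the onset of logarithmic anomalies, arXiv:2001.06432.

\bibitem{Doyon} Doyon B., Diffusion and superdiffusion from hydrodynamic projections, \emph{J. Stat. Phys.} \textbf{186} (2022), 25.

\bibitem{Ess} Esseen C.G., On the concentration function of a sum of independent random variables, \emph{Z. Wahrsch. Verw. Gebiete} \textbf{9} (1968), 290--308.

\bibitem{GV} Gopalakrishnan S., Vasseur R., Kinetic theory of spin diffusion and superdiffusion in XXZ spin chains, \emph{Phys. Rev. Lett.} \textbf{122} (2019), 127202.

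\bibitem{IDGVW} Ilievski E., De Nardis J., Gopalakrishnan S., Vasseur R., Ware B., Superuniversality of superdiffusion, \emph{Phys. Rev. X} \textbf{11} (2021), 031023, arXiv:2009.08425.

\bibitem{KIP} Krajnik \v Z., Ilievski E., Prosen T., Integrable matrix models in discrete space-time, \emph{SciPost Phys.} \textbf{9} (2020), 038, arXiv:2003.05957.

\bibitem{KP} Krajnik \v Z., Prosen T., Kardar--Parisi--Zhang physics in integrable rotationally symmetric dynamics on discrete space-time lattice, \emph{J. Stat. Phys.} \textbf{179} (2020), 110--130.

\bibitem{Lu} Lu J.-H., Coordinates on Schubert cells, Kostant's harmonic forms, and the Bruhat Poisson structure on $G/B$, \emph{Transform. Groups} \textbf{4} (1999), 355--374.

\bibitem{Muzzi} Muzzi C., Bhakuni D.S., Dalmonte M., Zadnik L., Xavier H.B., Superdiffusion and anomalous fluctuations in chiral integrable dynamics, arXiv:2510.26897.

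\bibitem{Pic} Pickrell D., Homogeneous Poisson structures on loop spaces of symmetric spaces, \emph{SIGMA} \textbf{4} (2008), 069.

\bibitem{PS} Pressley A., Segal G., Loop groups, Oxford University Press, 1986.

\bibitem{Sep} Sepp\"al\"ainen T., Scaling for a one-dimensional directed polymer with boundary conditions, \emph{Ann. Probab.} \textbf{40} (2012), 19--73.

\bibitem{SV} Stroock D.W., Varadhan S.R.S., Limit theorems for random walks on Lie groups, \emph{Sankhy\=a Ser. A} \textbf{35} (1973), 277--294.

\bibitem{Ves} Veselov A.P., Yang--Baxter maps: dynamical point of view, arXiv:math/0612814.

\bibitem{ZLKIP} Zadnik L., Ljubotina M., Krajnik \v Z., Ilievski E., Prosen T., Quantum many-body spin ratchets, arXiv:2406.01571.

\bibitem{XXZ} Microscopic proof of spin transport and crossover exponents in the XXZ chain at infinite temperature, preprint, arXiv:2612.51189.

\end{thebibliography}

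\end{document}
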